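\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{intro}{\topsep}{\topsep}{\itshape}{0pt}{\bfseries}{}{ }{\thmname{#1} \textnormal{\thmnote{#3}.}}
\theoremstyle{intro}
\newtheorem{introTheorem}{Theorem}
\newtheorem{introCorollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
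\newcommand{\cA}{\mathcal A}
\newcommand{\Nichols}{\mathfrak N}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\sHilb}{\mathrm{sHilb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{A Doplicher--Roberts theory for non-unitary braidings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\UU$ be a finitely generated rigid $C^*$-tensor category with an arbitrary braiding. We prove that the failure of the braiding to be unitary always comes from a Drinfeld--Jimbo quantum group and a bicharacter. More precisely, $\UU$ has a dominant braided functor to a graded product of $\Rep(G_q)$, for a compact semisimple group $G$ and positive parameters $q$, with a category whose braiding is unitary up to positive scalars. This functor is an equivalence if $\UU$ has trivial M\"uger center. Nothing is assumed about fusion rules, skein relations or fiber functors.

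As a first application, a non-symmetric braided category without nontrivial proper tensor subcategories is either unitarily braided or the representation category of an adjoint simple quantum group. As a second application we extend Doplicher--Roberts duality from unitary symmetries to self-adjoint braidings: every such category is the representation category of an extension of a compact group by a $q$-deformed compact connected Lie group.

The method is the reconstruction of a braided category from a Cartan part and a Nichols algebra, due to Creutzig, Lentner and Rupert. In our situation no free field realization is available, and we obtain the Cartan part from the growth of the braiding.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the theorem of Doplicher and Roberts \cite{DR89}, a rigid $C^*$-tensor category with simple unit and a unitary symmetry is the representation category of a compact group, up to a sign rule. The group is an output of the theorem, and nothing about it has to be known in advance. A compact Lie group $G$ also has Drinfeld--Jimbo deformations $G_q$ for $q>0$. Their representation categories are again rigid $C^*$-tensor categories. They are braided, and the braiding is self-adjoint rather than unitary.

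It is an old problem to extend Doplicher--Roberts duality to braided categories, see \cite{Pi26} for a history centered on conformal field theory. The examples fall into two groups. Categories from conformal field theory, among them the unitary modular categories, have unitary braidings. The categories $\Rep(G_q)$ do not. So one would like to know whether $\Rep(G_q)$ can be recognized from such abstract properties alone, and whether there are other non-unitary braidings. This article answers both questions for finitely generated categories.

\subsection{Characterizing braided unitary tensor categories}

We call a rigid $C^*$-tensor category with simple unit a \emph{unitary tensor category}. Braidings are not required to be compatible with the $*$-operation in any way. A braiding is \emph{essentially unitary} if $c_{X,Y}$ is a positive multiple of a unitary for all simple $X,Y$. By Lemma \ref{lm_bounded} it is then a unitary braiding times a positive bicharacter on a grading group.

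Our guide is the work of Creutzig, Lentner and Rupert \cite{CLR23} on logarithmic Kazhdan--Lusztig correspondences. They determine an unknown braided category $\UU$ from a simpler braided category $\CC$, its Cartan part. A commutative algebra provides a Borel category between $\UU$ and $\CC$. Passing to associated graded objects gives a splitting tensor functor to $\CC$. This functor produces a Hopf algebra $\Nichols$ in $\CC$, which is recognized as a Nichols algebra, and $\UU$ is then found in the Yetter--Drinfeld modules over $\Nichols$.

In \cite{CLR23} the category $\CC$ is supplied by a free field realization. We have to construct it, and we do so in Section \ref{sec_splitting}. If the braiding is not essentially unitary, then braiding with a large simple object is very far from unitary. The logarithm of its modulus, suitably rescaled, converges to a weight grading, for which the braiding of $\UU$ is triangular. The associated graded braiding defines a new braided category, and the process stops after finitely many steps.

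\begin{introTheorem}[\ref{thm_splitting}]
Let $\UU$ be a finitely generated braided unitary tensor category. Then there is a dominant unitary tensor functor $\Pi:\UU\to\CC$ to an $\R$-graded unitary tensor category with an essentially unitary braiding $c^0$, such that $\Pi(c)$ is triangular with diagonal part $c^0$.
\end{introTheorem}

In Section \ref{sec_roots} we show that the off-diagonal part of $\Pi(c)$ involves only bosons that are transparent for the unitary part of $c^0$. In Section \ref{sec_Nichols} we show that its coefficients span the Nichols algebra of a Cartan matrix of finite type.

To state the outcome, let $G$ be a simply connected compact semisimple Lie group, possibly trivial, and let $q$ consist of one parameter in $\R_{>0}\setminus\{1\}$ for each simple factor. The category $\Rep(G_q)$ is graded by the quotient $\Xi$ of the weight lattice by the root lattice. For a $\Xi$-graded braided category $\NN$ we put
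\begin{equation}\label{eq_product}
\NN\boxtimes_\Xi\Rep(G_q):=\bigoplus_{\xi\in\Xi}\NN_\xi\boxtimes\Rep(G_q)_\xi\ \subset\ \NN\boxtimes\Rep(G_q).
\end{equation}
Some components $\NN_\xi$ may be zero. Our main result is the following.

\begin{introTheorem}[\ref{thm_main}]
Let $\UU$ be a finitely generated braided unitary tensor category. Then there are $G$ and $q$, a $\Xi$-graded unitary tensor category $\NN$ with an essentially unitary braiding, and a dominant braided unitary tensor functor
$$\Psi:\UU\longrightarrow\NN\boxtimes_\Xi\Rep(G_q).$$
If $\UU$ has trivial M\"uger center, then $\Psi$ is an equivalence.
\end{introTheorem}

\subsection{Doplicher--Roberts duality for quantum groups}

The first application produces the Cartan--Killing list from assumptions that do not mention Lie theory.

\begin{introCorollary}[\ref{cor_simple}]
Let $\UU$ be a braided unitary tensor category which is not symmetric and has no tensor subcategories except $\Hilb$ and $\UU$. Then either the braiding is unitary, or $\UU\cong\Rep(G_q)_0$ as braided unitary tensor categories, with $G$ simple and $q\in\R_{>0}\setminus\{1\}$.
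\end{introCorollary}

The second application concerns \emph{self-adjoint} braidings, meaning $c_{X,Y}^*=c_{Y,X}$. A unitary symmetry is the same as a braiding that is both unitary and self-adjoint. Thus the next theorem describes what happens to the Doplicher--Roberts theorem when unitarity of the symmetry is dropped and self-adjointness is kept.

\begin{introTheorem}[\ref{thm_DR}]
Let $\UU$ be a finitely generated unitary tensor category with a self-adjoint braiding. Then $\UU\cong\Rep(\mathbb G)$ for a compact quantum group $\mathbb G$ which is an extension
$$1\longrightarrow L_\delta\longrightarrow\mathbb G\longrightarrow H\longrightarrow1$$
of an ordinary compact group $H$ by a Drinfeld--Jimbo deformation $L_\delta$ of a compact connected Lie group. The braiding is given by the $R$-matrix of $L_\delta$ and the sign rule of a $\Z_2$-grading of $\UU$.
\end{introTheorem}

We compare this with earlier work. The closest general result known to us is Galindo's theorem that every braiding on a unitary \emph{fusion} category is unitary \cite{Ga14}, see also \cite{Re23}. Theorem \ref{thm_main} says what replaces it when there are infinitely many simple objects. The recognition theorems for quantum group categories that we know start from the fusion rules of a given group, or from a given relation for the braiding. This is the case for Kazhdan--Wenzl \cite{KW93} and Tuba--Wenzl \cite{TW05} in the classical types, for the $C^*$-version in type $A$ \cite{Jo14}, for Hecke symmetries \cite{Hai05}, and for compact quantum groups of $SU(n)$ type \cite{NY16}. The characterizations in \cite{CLR23} assume an abelian equivalence with a given quantum group category. On the Hopf algebra side, \cite{Ro98,AS04} derive a Cartan matrix from growth conditions, but there the Cartan part is given.

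\subsection{Outlook}

We do not classify unitary braidings, which would include classifying all unitary modular categories. Also, if the M\"uger center is nontrivial, we do not list the extensions by it that can occur. Positivity is used throughout, and we leave open the analogue of Deligne's theorem \cite{De02}.

\begin{problem}
Is there a version of Theorem \ref{thm_main} for semisimple braided tensor categories of moderate growth?
\end{problem}

\section{Braidings on unitary tensor categories}

\subsection{Definitions}

Our references are \cite{LR97} and \cite[Chapter 2]{NT13}. A \emph{unitary tensor category} is a small rigid $C^*$-tensor category with simple unit $\one$, direct sums and subobjects. We take it to be strict and suppress the unitary structure morphisms of tensor functors. Tensor subcategories are full and closed under sums, subobjects and conjugates. An object $Z$ is a \emph{generator} if every simple object is contained in some $Z^{\otimes k}$. A functor is \emph{dominant} if every object of the target is contained in the image of some object. We use the following standard facts.

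\begin{itemize}
\item The category is semisimple and each $\End(X)$ is a finite-dimensional $C^*$-algebra. The dimension $d$ is additive and multiplicative, and $d(X)\geq1$ for $X\neq0$.
\item The standard solutions of the conjugate equations give faithful normalized traces $\tr$ on all $\End(X)$, $X\neq 0$. They are multiplicative under tensor products and invariant under isomorphisms. The standard solutions also give faithful positive partial traces.
\item A unitary tensor functor $\Pi$ is faithful and satisfies $d(\Pi X)\leq d(X)$.
\end{itemize}

A \emph{grading} by an abelian group assigns a degree to each simple object, such that $\deg W=\deg X+\deg Y$ whenever $W\subset X\otimes Y$. The gradings by $\R$ form a vector space $\fa(\UU)$. We regard $a\in\fa(\UU)$ as a natural family of self-adjoint $a_X\in\End(X)$ with $a_{X\otimes Y}=a_X\otimes1+1\otimes a_Y$. If $Z$ is a generator, then $a_Z$ determines $a$, so $\fa(\UU)$ is finite-dimensional.

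A \emph{braiding} is any natural family of isomorphisms $c_{X,Y}:X\otimes Y\to Y\otimes X$ with
\begin{equation}\label{eq_hexagon}
c_{X\otimes Y,W}=(c_{X,W}\otimes1)(1\otimes c_{Y,W}),\qquad c_{X,Y\otimes W}=(1\otimes c_{X,W})(c_{X,Y}\otimes1).
\end{equation}
An object $X$ is \emph{transparent} if $c_{Y,X}c_{X,Y}=1$ for all $Y$. These objects form the \emph{M\"uger center}. Since the category is pivotal, the unnormalized right partial trace $\theta_X$ of $c_{X,X}$ is a natural automorphism, the \emph{twist}, and
\begin{equation}\label{eq_twist}
\theta_{X\otimes Y}=c_{Y,X}c_{X,Y}(\theta_X\otimes\theta_Y),
\end{equation}
see \cite[Section 8.10]{EGNO}. For a unitary braiding, a transparent simple object has twist $1$ or $-1$, and is accordingly called a \emph{boson} or a \emph{fermion}.

\begin{assumption}\label{assumption}
Unless stated otherwise, $\UU$ is a unitary tensor category with a generator $Z$ and a braiding $c$.
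\end{assumption}

\subsection{The modulus of a braiding}

Put
$$P_{X,Y}=c_{X,Y}^*c_{X,Y},\qquad\Omega_{X,Y}=\log P_{X,Y}\in\End(X\otimes Y).$$
Both are natural in $X$ and $Y$. The cocycle property in the next lemma also underlies the polar decomposition arguments of \cite{Ga14,Re23}.

\begin{lemma}
We have
\begin{align}
P_{X\otimes Y,W}&=(1\otimes c_{Y,W})^*(P_{X,W}\otimes1)(1\otimes c_{Y,W}),\label{eq_congruence}\\
\Omega_{X\otimes Y,W}+\Omega_{X,Y}\otimes1&=\Omega_{X,Y\otimes W}+1\otimes\Omega_{Y,W}.\label{eq_cocycle}
\end{align}
\end{lemma}
\begin{proof}
The first identity follows from \eqref{eq_hexagon}. For the second, the braid relation gives two expressions for one morphism,
$$T=c_{Y\otimes X,W}(c_{X,Y}\otimes1)=c_{X,W\otimes Y}(1\otimes c_{Y,W}).$$
By naturality of $P$ we get $T^*T=P_{X\otimes Y,W}(P_{X,Y}\otimes1)=P_{X,Y\otimes W}(1\otimes P_{Y,W})$. In each product the two factors commute, again by naturality, so we may take logarithms.
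\end{proof}

\subsection{First examples}

\begin{example}[Bicharacters]
Let $\z$ be a real vector space with a real bilinear form $\delta$. The category $\Hilb_\z^\delta$ of finite-dimensional $\z$-graded Hilbert spaces has the essentially unitary braiding $v_\lambda\otimes v_\mu\mapsto e^{\delta(\lambda,\mu)}v_\mu\otimes v_\lambda$.
\end{example}

\begin{example}[A disconnected group]\label{exm_O2}
For $q\in\R_{>0}\setminus\{1\}$, the braiding $q^{nm}$ on $\Rep(SO(2))$ is invariant under $(n,m)\mapsto(-n,-m)$. It therefore defines a self-adjoint braiding on $\Rep(O(2))$, which is not essentially unitary. Here the functor of Theorem \ref{thm_main} is the restriction to $SO(2)$. The M\"uger center is $\Rep(\Z_2)$, and the functor is not an equivalence.
\end{example}

\subsection{Examples from quantum groups}\label{sec_QG}

We follow \cite[Sections 2.4 and 2.6]{NT13} and \cite{Ja96}. Let $\g$ be the complexified Lie algebra of a simply connected compact semisimple group $G$, with simple roots $\alpha_i$ and Cartan matrix $(a_{ij})$. Choose $q^{(k)}\in\R_{>0}\setminus\{1\}$ for each simple factor. On the real span of the roots let $\delta$ be the orthogonal sum of the forms $\log(q^{(k)})\,(-,-)_k$, where short roots have $(\alpha,\alpha)_k=2$. Put $q_i=e^{\delta(\alpha_i,\alpha_i)/2}$.

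The objects of $\Rep(G_q)$ are finite-dimensional Hilbert spaces graded by the weight lattice, with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$. With $K_i$ acting in degree $\lambda$ by $e^{\delta(\alpha_i,\lambda)}$, they satisfy the quantum Serre relations and
\begin{equation}\label{eq_relations}
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\qquad E_i^*=F_iK_i.
\end{equation}
The tensor product uses $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$ and $\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i$. The fusion rules are those of $G$.

The braiding is $\mathrm{flip}\circ\chi\,\Theta^q$. Here $\chi$ acts in bidegree $(\lambda,\mu)$ by $e^{\delta(\lambda,\mu)}$, and the quasi-$R$-matrix $\Theta^q=\sum_\gamma\Theta^q_\gamma$ has $\Theta^q_0=1$ and $\Theta^q_\gamma\in U_q(\g)^-_{-\gamma}\otimes U_q(\g)^+_\gamma$. It satisfies
\begin{equation}\label{eq_quasiR}
\Theta^q(E_i\otimes1+K_i\otimes E_i)=(E_i\otimes1+K_i^{-1}\otimes E_i)\Theta^q.
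\end{equation}
This braiding is self-adjoint, and the simple object of highest weight $\lambda$ has twist $e^{\delta(\lambda,\lambda+2\rho)}$. If $G$ is simple, then every nontrivial simple object of $\Rep(G_q)_0$ generates this tensor subcategory, because the adjoint group is simple. By \eqref{eq_twist} the braiding of $\Rep(G_q)_0$ is not essentially unitary.

To include a center, let $\z$ carry a symmetric form $\delta$. Let $\Lambda$ be a finitely generated subgroup of the product of $\z$ with the weight lattice, containing the roots. It is the character lattice of a compact connected Lie group $L$. The objects of $\Hilb^\delta_\z\boxtimes\Rep(G_q)$ with all degrees in $\Lambda$ form the representation category of a compact quantum group $L_\delta$, which we call a Drinfeld--Jimbo deformation of $L$.

\section{Splitting functors to a Cartan part}\label{sec_splitting}

\subsection{Definition}

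The following notion corresponds to the composite of the induction functor and the splitting functor in \cite[Section 4]{CLR23}. The model is the restriction from $G_q$ to a Levi subgroup.

\begin{definition}\label{def_splitting}
A \emph{splitting} of $\UU$ consists of a unitary tensor category $\CC$ with a braiding $c^0$, a grading $\hgt\in\fa(\CC)$ called the height, and a dominant unitary tensor functor $\Pi:\UU\to\CC$ with the following property. For all $X,Y$ the morphism
$$\Theta_{X,Y}:=(c^0_{\Pi X,\Pi Y})^{-1}\,\Pi(c_{X,Y})\in\End(\Pi X\otimes\Pi Y)$$
is the identity plus terms which strictly raise the height of the second factor.
\end{definition}

Such terms lower the height of the first factor by the same amount. We omit $\Pi$ in subscripts. Comparing \eqref{eq_hexagon} for $c$ and $c^0$ gives
\begin{align}
\Theta_{X\otimes Y,W}&=(1\otimes c^0_{Y,W})^{-1}(\Theta_{X,W}\otimes1)(1\otimes c^0_{Y,W})\,(1\otimes\Theta_{Y,W}),\label{eq_Theta1}\\
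\Theta_{X,Y\otimes W}&=(c^0_{X,Y}\otimes1)^{-1}(1\otimes\Theta_{X,W})(c^0_{X,Y}\otimes1)\,(\Theta_{X,Y}\otimes1).\label{eq_Theta2}
\end{align}
Since $\Theta$ is natural, it is therefore enough to check the condition for $X=Y=Z$.

\subsection{A criterion for essential unitarity}

Put $\kappa(X,Y)=\|c_{X,Y}\|\,\|c_{X,Y}^{-1}\|$. We call $c$ \emph{bounded} if, for every simple $V$, both $\kappa(X,V)$ and $\kappa(V,X)$ stay bounded as $X$ runs through the simple objects.

\begin{lemma}\label{lm_bounded}
Suppose $c$ is bounded. Then there are a unitary braiding $u$ and a real function $\delta$ on pairs of simple objects, which is a grading in each variable, such that $c_{X,Y}=e^{\delta(X,Y)}u_{X,Y}$ for all simple $X,Y$.
\end{lemma}
\begin{proof}
For an isomorphism $T:X\to X'$ of nonzero objects put $\ell(T)=\frac12\tr\log(T^*T)$. If $T_V$ is the matrix of $T$ in orthonormal bases of the multiplicity spaces of the simple object $V$, then
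$$\ell(T)=\sum_V\frac{d(V)}{d(X)}\log|\det T_V|.$$
Hence $\ell$ is additive under composition. Also $\ell(T\otimes1)=\ell(1\otimes T)=\ell(T)$. Define $\delta(X,Y)=\ell(c_{X,Y})$ for all nonzero objects. In each variable, $\delta$ turns tensor products into sums, by \eqref{eq_hexagon}, and direct sums into averages weighted by dimension.

Fix simple objects $V,V'$ and $W\subset V\otimes V'$. Let $C$ bound $\kappa(X,V)$ and $\kappa(X,V')$ for all simple $X$. For such $X$ the singular values of $c_{X,V}$ are within a factor $C$ of $e^{\delta(X,V)}$, and likewise for $V'$. So the singular values of $c_{X,V\otimes V'}$, and of its direct summand $c_{X,W}$, are within a factor $C^2$ of $e^{\delta(X,V)+\delta(X,V')}$. Thus
$$\varepsilon(X):=\delta(X,W)-\delta(X,V)-\delta(X,V')$$
satisfies $|\varepsilon(X)|\leq2\log C$ for simple $X$, and by averaging for all $X\neq0$. Since $\varepsilon(X^{\otimes n})=n\varepsilon(X)$, we get $\varepsilon=0$. So $\delta$ is a grading in the second variable, and in the same way in the first.

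Consequently $u_{X,Y}=e^{-\delta(X,Y)}c_{X,Y}$, for simple $X,Y$, defines a braiding. Fix a simple $V$ and put $Q_X=u_{X,V}^*u_{X,V}$. Then $\|Q_X^{\pm1}\|\leq C^2$ for simple $X$, hence for all $X$. By \eqref{eq_congruence} for $u$ we have
$$\tr(Q_{X\otimes Y}^{\pm1})=\tr\Big((Q_X^{\pm1}\otimes1_Y)\big(1_X\otimes(u_{Y,V}u_{Y,V}^*)^{\pm1}\big)\Big)=\tr(Q_X^{\pm1})\tr(Q_Y^{\pm1}),$$
because the partial trace over $Y$ of an endomorphism of $V\otimes Y$ is a scalar. Taking tensor powers shows $\tr(Q_X^{\pm1})\leq1$. So the positive element $Q_X+Q_X^{-1}-2$ has trace at most $0$, and $Q_X=1$.
\end{proof}

\begin{remark}
On a fusion category every braiding is bounded and every real grading is zero. In this case the lemma is the theorem of \cite{Ga14}.
\end{remark}

\subsection{Splittings from unbounded braidings}

In the next proof, natural transformations $-\otimes X\to-\otimes Y$ serve as new morphisms $X\to Y$. We take this device from the Poisson boundary of Neshveyev and Yamashita \cite{NY17}, although no random walk is used here. For quantum groups the resulting triangularity is familiar from the asymptotics of exchange matrices \cite{EV99}.

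\begin{lemma}\label{lm_unbounded}
Suppose $c$ is not bounded. Then $\UU$ has a splitting $\Pi:\UU\to\CC$ such that $\Pi Z$ has greater length than $Z$, and such that every real grading of $\UU$ extends to $\CC$.
\end{lemma}
\begin{proof}
A splitting for the reverse braiding $c_{Y,X}^{-1}$ gives one for $c$, if we reverse $c^0$ and change the sign of the height. So we may assume that there are simple objects $V$ and $x_1,x_2,\ldots$ with $\kappa(x_n,V)\to\infty$.

\medskip\noindent\emph{a) Normalization.} Choose $a_n\in\fa(\UU)$ for which
$$s_n:=\|\Omega_{x_n,Z}-1\otimes(a_n)_Z\|$$
is minimal. For all objects $y,X$ put $\Omega^n_{y,X}=\Omega_{y,X}-1\otimes(a_n)_X$. The two terms commute. Hence $\|\Omega^n_{y,X}\|\leq r$ means that $c_{y,X}(1\otimes e^{-a_n/2})$ and its inverse have norm at most $e^{r/2}$. The second hexagon then gives
$$\|\Omega^n_{y,X\otimes Y}\|\leq\|\Omega^n_{y,X}\|+\|\Omega^n_{y,Y}\|.$$
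So $\|\Omega^n_{x_n,X}\|\leq k_Xs_n$ with $k_X$ independent of $n$. In particular $\kappa(x_n,V)\leq e^{k_Vs_n}$, and $s_n\to\infty$. We may assume $s_n\geq1$. From \eqref{eq_cocycle} we get
\begin{equation}\label{eq_cocycleN}
\Omega^n_{y\otimes X,Y}+\Omega^n_{y,X}\otimes1=\Omega^n_{y,X\otimes Y}+1\otimes\Omega_{X,Y}.
\end{equation}
Taking $y=x_n$ shows that the sequence $\Omega^n_{x_n\otimes M,X}/s_n$ is bounded for all objects $M,X$.

\medskip\noindent\emph{b) The limit category.} Fix a free ultrafilter on $\mathbb N$. Let $\MM$ be the $C^*$-category with the same objects as $\UU$, in which a morphism $M\to N$ is a bounded sequence in $\Hom_\UU(x_n\otimes M,x_n\otimes N)$, modulo sequences whose norm tends to zero along the ultrafilter. The dimension of the $n$-th space is the multiplicity of $x_n$ in $x_n\otimes N\otimes\bar M$, which is at most $d(M)d(N)$. So $\MM$ has finite-dimensional morphism spaces, and $\End_\MM(\one)=\C$.

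Each $X\in\UU$ defines an endofunctor $-\otimes X$ of $\MM$. Let $\cA$ again have the objects of $\UU$, with morphisms $X\to Y$ the natural transformations $T=(T_M)_M$ from $-\otimes X$ to $-\otimes Y$. It is a strict monoidal $*$-category with
$$(T\otimes1_W)_M=T_M\otimes1_W,\qquad(1_W\otimes T)_M=T_{M\otimes W};$$
the interchange law is naturality. Sending $f$ to $(1\otimes f)_M$ embeds $\UU$ into $\cA$.

Define $(D_X)_M$ as the class of the sequence $-\Omega^n_{x_n\otimes M,X}/s_n$. Since $\Omega$ is natural in the first variable, $D_X$ is a self-adjoint element of $\End_\cA(X)$. It is natural for morphisms of $\UU$. Dividing \eqref{eq_cocycleN} for $y=x_n\otimes M$ by $s_n$ gives
$$D_{X\otimes Y}=D_X\otimes1+1\otimes D_Y.$$
Let $p^t_X\in\End_\cA(X)$, for $t\in\R$, be the spectral projections of $D_X$. At each $M$ only finitely many are nonzero. We call $t$ the height.

\medskip\noindent\emph{c) Triangularity.} We claim that neither $c_{X,Y}$ nor its inverse lowers the height of $Y$:
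\begin{equation}\label{eq_triangular}
(p_Y^{t'}\otimes1)\,c_{X,Y}\,(1\otimes p_Y^t)=0,\qquad(1\otimes p_Y^{t'})\,c_{X,Y}^{-1}\,(p_Y^t\otimes1)=0\qquad\text{for }t'<t.
\end{equation}
Fix $M$, and write
$$y=x_n\otimes M,\qquad\sigma=1_y\otimes c_{X,Y},\qquad H_n=-\Omega^n_{y\otimes X,Y}/s_n,\qquad H_n'=-(\Omega^n_{y,Y}\otimes1_X)/s_n.$$
By \eqref{eq_congruence} and naturality of $c$ we have $\sigma^*e^{-s_nH_n'}\sigma=e^{-s_nH_n}$. Therefore
$$\sigma=e^{s_nH_n'/2}\,U_n\,e^{-s_nH_n/2},\qquad\sigma^{-1}=e^{s_nH_n/2}\,U_n^*\,e^{-s_nH_n'/2}$$
with $U_n$ unitary. Let $\eta=(t-t')/4$. Choose continuous $f,f':\R\to[0,1]$ with $f(t)=f'(t')=1$, supported within distance $\eta$ of $t$ and $t'$ respectively. Then
$$\|f'(H_n')\,\sigma\,f(H_n)\|\leq e^{-s_n\eta},\qquad\|f'(H_n)\,\sigma^{-1}f(H_n')\|\leq e^{-s_n\eta}.$$
Continuous functional calculus commutes with the passage to $\MM$, so \eqref{eq_triangular} follows.

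\medskip\noindent\emph{d) The associated graded braiding.} Put
$$c^0_{X,Y}=\sum_t(p_Y^t\otimes1)\,c_{X,Y}\,(1\otimes p_Y^t).$$
By \eqref{eq_triangular} it is invertible, and its inverse is the corresponding part of $c_{X,Y}^{-1}$. Since $c_{X,Y}$ preserves the total height, it does not raise the height of $X$, and $c^0_{X,Y}$ is also its part preserving the height of $X$. As $c^0_{X,Y}$ intertwines $1\otimes D_Y$ and $D_Y\otimes1$, the spectrum of $(D_Y)_X$ equals that of $(D_Y)_\one$ for every $X\neq0$. So only finitely many $p_Y^t$ are nonzero.

In the first identity of \eqref{eq_hexagon} no factor lowers the height of $W$, and in the second no factor raises the height of $X$. Taking the parts which preserve these heights shows that $c^0$ satisfies \eqref{eq_hexagon}.

Let $\CC_0\subset\cA$ be the linear monoidal subcategory generated by $\UU$ and all $p_X^t$. It is closed under $*$ and contains $c^0$ and its inverse. The family $c^0$ is natural in both variables for morphisms of $\UU$ and for the $p_X^t$. By the hexagons, naturality passes to tensor products with identity morphisms. So $c^0$ is a braiding on $\CC_0$.

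In particular every $T:X\to Y$ in $\CC_0$ satisfies $1_M\otimes T=c^0_{Y,M}(T\otimes1_M)(c^0_{X,M})^{-1}$. Evaluating at $\one$ shows that $T_M$ is determined by $T_\one$. Thus $T\mapsto T_\one$ is a faithful $*$-functor $\CC_0\to\MM$. Hence $\CC_0$ is a $C^*$-category with finite-dimensional morphism spaces and $\End(\one)=\C$.

Let $\CC$ be the completion of $\CC_0$ under subobjects. Its objects are summands of objects of $\UU$, so it is rigid. Thus $\CC$ is a braided unitary tensor category, and the inclusion $\Pi:\UU\to\CC$ is dominant. The generating morphisms commute with $D$ and with every $a\in\fa(\UU)$, so these define gradings of $\CC$. With $\hgt=D$, the functor $\Pi$ is a splitting by \eqref{eq_triangular}.

\medskip\noindent\emph{e) The length increases.} Suppose every simple summand of $Z$ stays simple in $\CC$, and hence has a single height. Every simple object of $\UU$ lies in a tensor product of such summands, so it has a single height as well. Then $D$ comes from some $a\in\fa(\UU)$. This means that $\|\Omega^n_{x_n,Z}+s_n(1\otimes a_Z)\|/s_n$ tends to zero along the ultrafilter, contradicting the minimality of $s_n$.
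\end{proof}

\subsection{Main theorem of this section}

\begin{theorem}\label{thm_splitting}
Let $\UU$ be as in Assumption \ref{assumption}. Then $\UU$ has a splitting $\Pi:\UU\to\CC$ for which $c^0$ is essentially unitary.
\end{theorem}
\begin{proof}
The identity functor with height $0$ is a splitting. For every splitting, the length of $\Pi Z$ is at most $d(\Pi Z)\leq d(Z)$. Choose a splitting $\Pi_1:\UU\to\CC_1$ for which this length is maximal. Note that $\Pi_1Z$ generates $\CC_1$.

Suppose the braiding of $\CC_1$ is not bounded. Lemma \ref{lm_unbounded} gives a splitting $\Pi_2:\CC_1\to\CC_2$ which increases the length of $\Pi_1Z$, and $\hgt_1$ extends to $\CC_2$. For $\Pi_2\Pi_1$ we have
$$\Theta_{Z,Z}=\Theta^{(2)}_{\Pi_1Z,\Pi_1Z}\;\Pi_2(\Theta^{(1)}_{Z,Z}).$$
On the second tensor factor, $\Theta^{(2)}-1$ strictly raises $\hgt_2$, and it preserves $\hgt_1$ by naturality. The finitely many homogeneous terms of $\Pi_2(\Theta^{(1)}_{Z,Z})-1$ strictly raise $\hgt_1$. So $\Pi_2\Pi_1$ is a splitting for the height $\hgt_1+\epsilon\hgt_2$ with $\epsilon>0$ small. This contradicts maximality. Hence the braiding of $\CC_1$ is bounded, and Lemma \ref{lm_bounded} applies.
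\end{proof}

We fix such a splitting from now on, and put $\Gamma=\fa(\CC)^*$. Then $\CC$ is graded by $\Gamma$, the degrees occurring in $\Pi Z$ span $\Gamma$, and $\hgt$ is a linear form on $\Gamma$. The function $\delta$ of Lemma \ref{lm_bounded} is a bilinear form on $\Gamma$. If $\chi$ acts in bidegree $(\lambda,\mu)$ by $e^{\delta(\lambda,\mu)}$, then
\begin{equation}\label{eq_factorization}
\Pi(c)=u\,\chi\,\Theta,\qquad\Theta=\sum_\gamma\Theta_\gamma,\qquad\Theta_0=1.
\end{equation}
Here $u$ is a unitary braiding on $\CC$, and $\Theta_\gamma$ shifts the bidegree by $(-\gamma,\gamma)$. By \eqref{eq_Theta1} and \eqref{eq_Theta2}, all $\gamma$ that occur lie in the monoid generated by the finitely many nonzero ones occurring in $\Theta_{Z,Z}$. These have positive height, so only finitely many $\gamma$ occur below any given height.

\section{The off-diagonal part of the braiding}\label{sec_roots}

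\subsection{Comparing the braiding with its adjoint}

Let $m_{A,B}=u_{B,A}u_{A,B}$ be the monodromy of $u$. Let $b$ act in bidegree $(\lambda,\mu)$ by $e^{\delta(\mu,\lambda)-\delta(\lambda,\mu)}$.

\begin{lemma}\label{lm_adjoint}
Put $w_{X,Y}=c_{Y,X}(c_{X,Y}^*)^{-1}$. Then $\Pi(w_{X,Y})=m_{X,Y}b_{X,Y}$, and both $m_{X,Y}$ and $b_{X,Y}$ lie in $\Pi(\End(X\otimes Y))$. Moreover
\begin{equation}\label{eq_adjoint}
\Theta_{X,Y}^*=\chi\,u_{X,Y}^{-1}\,\Theta_{Y,X}\,u_{X,Y}\,\chi^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
We may take $X,Y$ simple. We have $w_{X,Y}=c_{Y,X}c_{X,Y}P_{X,Y}^{-1}$, and $c_{Y,X}c_{X,Y}$ is central in $\End(X\otimes Y)$ by \eqref{eq_twist}. So $w_{X,Y}$ is normal. On the other hand
$$\Pi(w_{X,Y})=c^0_{Y,X}\,\Theta_{Y,X}\,(c^{0\,*}_{X,Y})^{-1}(\Theta_{X,Y}^*)^{-1},$$
and both $\Theta_{Y,X}-1$ and $(\Theta^*_{X,Y})^{-1}-1$ strictly lower the height of $\Pi Y$. A normal block triangular matrix is block diagonal. Hence
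$$\Pi(w_{X,Y})=c^0_{Y,X}(c^{0\,*}_{X,Y})^{-1}=m_{X,Y}b_{X,Y}.$$
Comparing the two expressions gives \eqref{eq_adjoint}. Finally, $m$ and $b$ are the factors in the polar decomposition of $\Pi(w)$, which $\Pi$ preserves.
\end{proof}

\subsection{Transparency}

For objects $A,B$ of a unitary tensor category, Frobenius reciprocity gives an isomorphism
\begin{equation}\label{eq_channels}
\bigoplus_{\alpha\text{ simple}}\Hom(A,A\otimes\alpha)\otimes\Hom(\alpha\otimes B,B)\;\cong\;\End(A\otimes B),\qquad F\otimes E\mapsto(1\otimes E)(F\otimes1).
\end{equation}
The \emph{channels} of an endomorphism are the $\alpha$ at which it has a nonzero component. The summand for $\alpha=\one$ is $\End(A)\otimes\End(B)$. Every summand is a bimodule over this algebra.

\begin{lemma}\label{lm_transparent}
\begin{enumerate}[a)]
\item If $\Theta_\gamma\neq0$, then $\delta(\gamma,\mu)=\delta(\mu,\gamma)$ for all $\mu\in\Gamma$.
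\item All channels of all $\Theta_{X,W}$ are transparent for $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lm_adjoint} and naturality, $\Theta_{X\otimes Y,W}$ commutes with $m_{X,Y}\otimes1$ and with $b_{X,Y}\otimes1$. These two operators preserve the degree of each tensor factor. So they also commute with the part of $\Theta_{X\otimes Y,W}$ that preserves the height of $\Pi Y$. By \eqref{eq_Theta1} this part is
$$(1\otimes c^0_{Y,W})^{-1}(\Theta_{X,W}\otimes1)(1\otimes c^0_{Y,W}).$$

a) Commutation with $b$ says that $\delta(\mu,\lambda)-\delta(\lambda,\mu)$ does not change when $\lambda$ is shifted by $-\gamma$, for every degree $\mu$ of $\Pi Y$. These degrees span $\Gamma$.

b) For $A,B,N\in\CC$ consider the endomorphism
$$m'_{A,B,N}=(1\otimes u_{N,B})(m_{A,N}\otimes1)(1\otimes u_{N,B})^{-1}=(u_{A,B}\otimes1)^{-1}(1\otimes m_{A,N})(u_{A,B}\otimes1)$$
of $A\otimes B\otimes N$. The two expressions agree by naturality of $u_{A\otimes N,B}$. The hexagons give
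$$m_{A\otimes B,N}=m'_{A,B,N}(1\otimes m_{B,N}).$$
Take $A=\Pi X$, $B=\Pi W$ and $N=\Pi Y$. We have shown that $\Theta_{X,W}\otimes1$ commutes with $m'_{A,B,N}$. It commutes with $m_{A\otimes B,N}$ by naturality. Hence it commutes with $1\otimes m_{B,N}$.

Expand $\Theta_{X,W}$ by \eqref{eq_channels}, using a basis of each $\Hom(A,A\otimes\alpha)$, and let $E:\alpha\otimes B\to B$ be a nonzero coefficient. By \eqref{eq_channels} for the pair $A$, $B\otimes N$, the commutation just proved gives
$$(E\otimes1)(1\otimes m_{B,N})=m_{B,N}(E\otimes1)=(E\otimes1)\,m_{\alpha\otimes B,N}.$$
So $(E\otimes1)(m'_{\alpha,B,N}-1)=0$. With $E'=E\,u_{\alpha,B}^{-1}:B\otimes\alpha\to B$ this reads
$$(E'\otimes1_N)\big(1_B\otimes(m_{\alpha,N}-1)\big)=0.$$
Under Frobenius reciprocity, $E'$ becomes a nonzero morphism $\hat E:\alpha\to\bar B\otimes B$ with $(\hat E\otimes1)(m_{\alpha,N}-1)=0$. Since $\alpha$ is simple, $\hat E$ has a left inverse, so $m_{\alpha,N}=1$. As $\Pi$ is dominant, $\alpha$ is transparent.
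\end{proof}

\subsection{Removing bosons and excluding fermions}

We use M\"uger's crossed product, which rests on the theorem of Doplicher and Roberts.

\begin{theorem}[{\cite[Sections 3 and 4]{Mu00}}]\label{thm_Mueger}
Let $\CC$ be a unitary tensor category with a unitary braiding. There are a unitary tensor category $\KK$ with a unitary braiding and a dominant braided unitary tensor functor $\CC\to\KK$ which sends every boson to a multiple of $\one$.
\end{theorem}

We apply this to $(\CC,u)$ and write $u$ also for the braiding of $\KK$. The product of two fermions is a sum of bosons. So if $\CC$ has fermions, they all become multiples of a single invertible object $\psi\in\KK$ with $\psi\otimes\psi\cong\one$. By Lemma \ref{lm_twist} its twist is $-1$, that is $u_{\psi,\psi}=-1$.

Let $\Phi:\UU\to\CC\to\KK$ be the composite. Each $\Phi X$ inherits an orthogonal $\Gamma$-grading, natural in $X$ and compatible with tensor products. The formulas \eqref{eq_Theta1}, \eqref{eq_Theta2}, \eqref{eq_factorization} and \eqref{eq_adjoint} remain valid for $\Phi$, with $c^0=u\chi$. Put $\fE_X=\End_\KK(\Phi X)$. This finite-dimensional $C^*$-algebra contains operators that shift degrees. Let $K_\gamma\in\fE_X$ act in degree $\mu$ by $e^{\delta(\gamma,\mu)}$.

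\begin{lemma}\label{lm_even}
We have $\Theta_{X,Y}\in\fE_X\otimes\fE_Y$ for all $X,Y$.
\end{lemma}
\begin{proof}
By Lemma \ref{lm_transparent} the only possible channels in $\KK$ are $\one$ and $\psi$. Call the corresponding parts even and odd. Parities add under composition. Suppose some $\Theta_\gamma$ has a nonzero odd part $T$, and take such a $\gamma$ of minimal height. Then \eqref{eq_Theta2} gives
$$T_{X,Y\otimes W}=T_{X,Y}\otimes1+(c^0_{X,Y}\otimes1)^{-1}(1\otimes T_{X,W})(c^0_{X,Y}\otimes1).$$
Fix $X$ and apply a linear form on $\Hom(\Phi X,\Phi X\otimes\psi)$ to the first factor in \eqref{eq_channels}. For a suitable choice we obtain a nonzero natural family $E_Y:\psi\otimes\Phi Y\to\Phi Y$ raising degrees by $\gamma$. By naturality of $u$ it satisfies
$$E_{Y\otimes W}=x+y,\qquad x=E_Y\otimes1,\qquad y=(K_\gamma\otimes E_W)(u_{\psi,\Phi Y}\otimes1).$$
We move $E_Y^*K_\gamma:\Phi Y\to\psi\otimes\Phi Y$ through the braiding, and use $u_{\psi,\psi}=-1$ and $E_Y^*K_\gamma=e^{\delta(\gamma,\gamma)}(1\otimes K_\gamma)E_Y^*$. This gives
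\begin{align*}
x^*y&=(1_{\psi\otimes\Phi Y}\otimes E_W)(u_{\psi,\psi\otimes\Phi Y}\otimes1)(1_\psi\otimes E_Y^*K_\gamma\otimes1)\\
&=-e^{\delta(\gamma,\gamma)}\;1_\psi\otimes(yx^*).
\end{align*}
Now let $W=\bar Y$, and let $r:\one\to\Phi Y\otimes\Phi\bar Y$ be the image of the coevaluation. Since $E_\one=0$ for degree reasons, naturality gives $(x+y)(1_\psi\otimes r)=0$ and $r^*(x+y)=0$. Therefore
\begin{align*}
(1\otimes r^*)\,x^*x\,(1\otimes r)&=-(1\otimes r^*)\,x^*y\,(1\otimes r)\\
&=e^{\delta(\gamma,\gamma)}\,1_\psi\otimes(r^*yx^*r)=-e^{\delta(\gamma,\gamma)}\,1_\psi\otimes(r^*xx^*r).
\end{align*}
The left side is $\geq0$ and the right side is $\leq0$. So $(E_Y\otimes1)(1\otimes r)=0$, and by rigidity $E_Y=0$ for all $Y$. This is a contradiction.
\end{proof}

\section{The Nichols algebra and its double}\label{sec_Nichols}

\subsection{The Hopf algebras \texorpdfstring{$\Nichols^\pm$}{N}}

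Let $\fE=\prod_{X\text{ simple}}\fE_X$ be the $*$-algebra of natural endomorphisms of $\Phi$. For $a\in\fE$ we write $\Delta(a)=\sum a'\otimes a''$ if $a_{X\otimes Y}=\sum a'_X\otimes a''_Y$ for all $X,Y$. Conjugation by $u$ acts on $\fE_X\otimes\fE_Y$ as the flip. So by Lemma \ref{lm_even} we can treat $\chi\Theta$ like an ordinary $R$-matrix and consider the spans of its legs, as in \cite{Ra93}.

Let $\Nichols^+_\gamma\subset\fE$ be spanned by the elements $(\varphi\otimes\mathrm{id})(\Theta_\gamma)_{X,\bullet}$, for all $X$ and all linear forms $\varphi$ on $\fE_X$. Define $\Nichols^-_\gamma$ in the same way from the first leg; its elements have degree $-\gamma$. Put $\Nichols^\pm=\bigoplus_\gamma\Nichols^\pm_\gamma$. By Lemma \ref{lm_transparent} a), the identities \eqref{eq_Theta1} and \eqref{eq_Theta2} become
\begin{equation}\label{eq_legs}
\Theta_{X\otimes Y,W}=\sum_\gamma(\Theta_\gamma)_{13}(K_\gamma^{-1})_2\,\Theta_{23},\qquad\Theta_{X,Y\otimes W}=\sum_\gamma(\Theta_\gamma)_{13}(K_\gamma)_2\,\Theta_{12}.
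\end{equation}
Hence $\Nichols^\pm$ are subalgebras with $\Nichols^\pm_0=\C$. They are generated by the legs obtained from the generator $Z$, which span finite-dimensional spaces. Since nonzero degrees have positive height, each $\Nichols^\pm_\gamma$ is finite-dimensional.

It follows that $\Theta_\gamma$ is a nondegenerate tensor in $\Nichols^-_\gamma\otimes\Nichols^+_\gamma$. It defines a graded perfect pairing $\langle-,-\rangle$ between $\Nichols^-$ and $\Nichols^+$, and $\Theta=\sum_kf_k\otimes e_k$ for homogeneous dual bases. With $|k|$ the degree of $e_k$, formula \eqref{eq_legs} says
\begin{equation}\label{eq_coproducts}
\Delta(E)=\sum_{k,l}\langle f_kf_l,E\rangle\,K_{|k|}e_l\otimes e_k,\qquad\Delta(F)=\sum_{k,l}\langle F,e_ke_l\rangle\,f_k\otimes K_{|k|}^{-1}f_l
\end{equation}
for $E\in\Nichols^+$ and $F\in\Nichols^-$.

For $\gamma\neq0$ we call $E\in\Nichols^+_\gamma$ \emph{primitive} if $\Delta(E)=E\otimes1+K_\gamma\otimes E$, and $F\in\Nichols^-_\gamma$ primitive if $\Delta(F)=F\otimes K_\gamma^{-1}+1\otimes F$. We call sums of products of two elements of nonzero degree \emph{decomposable}. By \eqref{eq_coproducts}, an element is primitive if and only if it is orthogonal to all decomposable elements of the other algebra.

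\begin{lemma}\label{lm_primitive}
\begin{enumerate}[a)]
\item The map $E\mapsto E^*K_\gamma^{-1}$ is an antilinear bijection $\Nichols^+_\gamma\to\Nichols^-_\gamma$, and it restricts to a bijection on primitive elements.
\item If $E\in\Nichols^+_\gamma$ and $F\in\Nichols^-_{\gamma'}$ are primitive, then
\begin{align}
\Theta(E\otimes1+K_\gamma\otimes E)&=(E\otimes1+K_\gamma^{-1}\otimes E)\Theta,\label{eq_intertwine}\\
[E,F]&=\langle F,E\rangle(K_\gamma-K_\gamma^{-1}).\label{eq_linking}
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
a) Formula \eqref{eq_adjoint} reads $\Theta^*=\chi\Theta_{21}\chi^{-1}$, that is
$$\sum_{|k|=\gamma}f_k^*\otimes e_k^*=e^{-\delta(\gamma,\gamma)}\sum_{|k|=\gamma}e_kK_\gamma^{-1}\otimes f_kK_\gamma.$$
Comparing second legs gives $(\Nichols^+_\gamma)^*=\Nichols^-_\gamma K_\gamma$. The statement on primitive elements follows because $\Delta$ respects products and adjoints, and $K_\gamma$ is self-adjoint and grouplike.

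b) Naturality of $E$ gives $\Phi(c_{X,Y})E_{X\otimes Y}=E_{Y\otimes X}\Phi(c_{X,Y})$. After cancelling $u$ this is
$$\chi\Theta(E\otimes1+K_\gamma\otimes E)=(1\otimes E+E\otimes K_\gamma)\chi\Theta,$$
which is equivalent to \eqref{eq_intertwine}. Now pair the second leg of \eqref{eq_intertwine} with $F$. As $F$ is orthogonal to decomposable elements, we get $FE+\langle F,E\rangle K_\gamma=EF+\langle F,E\rangle K_\gamma^{-1}$.
\end{proof}

\subsection{Recognition statements}

In \cite[Section 5]{CLR23} the Nichols algebra is recognized from prior knowledge of its graded dimension or its product. We have no such knowledge, and use positivity instead.

\begin{lemma}\label{lm_Nichols}
Let $E\in\Nichols^+_\gamma$ be primitive and nonzero. Then $\langle E^*K_\gamma^{-1},E\rangle\neq0$ and $\delta(\gamma,\gamma)\neq0$. The primitive elements of $\Nichols^+$ and $\Nichols^-$ span finite-dimensional spaces, which are dual to each other and generate these algebras.
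\end{lemma}
\begin{proof}
Put $F=E^*K_\gamma^{-1}$ and suppose $[E,F]=0$. Then $EE^*=e^{-\delta(\gamma,\gamma)}E^*E$. In each matrix block of $\fE$ this gives $\ker E=\ker E^*=(\operatorname{im}E)^\perp$. But $E$ is nilpotent there, because it has nonzero degree. So $E=0$, a contradiction. By \eqref{eq_linking} we conclude that $\langle F,E\rangle\neq0$ and $K_\gamma\neq1$.

If $\delta(\gamma,\gamma)=0$, then $E$ and $F$ preserve each eigenspace of $K_\gamma$ in each matrix block. Taking the trace of \eqref{eq_linking} on it shows that the positive eigenvalue is $1$. This contradicts $K_\gamma\neq1$.

By the first statement and Lemma \ref{lm_primitive} a), the pairing is perfect on primitive elements of each degree. So in each nonzero degree the primitive elements are a complement to the decomposable ones. Hence they generate, and their span is finite-dimensional because $\Nichols^\pm$ are finitely generated.
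\end{proof}

Choose a homogeneous basis $(E_i)_{i\in I}$ of the primitive elements of $\Nichols^+$, with degrees $\alpha_i$. Put
$$K_i=K_{\alpha_i},\qquad q_i=e^{\delta(\alpha_i,\alpha_i)/2}\neq1,\qquad\alpha_i^\vee=\frac{2\delta(\alpha_i,-)}{\delta(\alpha_i,\alpha_i)},\qquad a_{ij}=\alpha_i^\vee(\alpha_j).$$
Let $F_i$ be the primitive elements with $\langle F_i,E_j\rangle=\delta_{ij}/(q_i-q_i^{-1})$.

\begin{lemma}\label{lm_Cartan}
The $\alpha_i$ are linearly independent, $(a_{ij})$ is a Cartan matrix of finite type, and $\alpha_i^\vee(\mu)\in\Z$ for every degree $\mu$ occurring in some $\Phi X$. After rescaling, the $E_i$ and $F_i$ satisfy \eqref{eq_relations} and the quantum Serre relations.
\end{lemma}
\begin{proof}
The commutator relation in \eqref{eq_relations} is \eqref{eq_linking}. So $E_i,F_i,K_i$ define an action of $U_{q_i}(\mathfrak{sl}_2)$ on each of the finite-dimensional graded Hilbert spaces $\Hom_\KK(N,\Phi X)$, with $N$ simple. The parameter $q_i$ is not a root of unity and $K_i$ is positive, so these are modules of type 1. By the representation theory of $U_{q_i}(\mathfrak{sl}_2)$ \cite[Chapter 2]{Ja96}, the degrees $\mu$ of $\Phi X$ satisfy $\alpha_i^\vee(\mu)\in\Z$ and are permuted by the reflection $s_i(\mu)=\mu-\alpha_i^\vee(\mu)\alpha_i$.

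The adjoint action \cite[4.18]{Ja96},
$$\ad(E_i)a=E_ia-K_iaK_i^{-1}E_i,\qquad\ad(F_i)a=[F_i,a]K_i,\qquad\ad(K_i)a=K_iaK_i^{-1},$$
makes $\fE_X$ a finite-dimensional module of type 1 as well. For $j\neq i$, the element $E_j$ has weight $a_{ij}$ and is killed by $\ad(F_i)$. It is nonzero for some $X$. Hence $a_{ij}\in\Z_{\leq0}$, and $\ad(E_i)^{1-a_{ij}}E_j=0$ for all $X$. These are the Serre relations for the $E_i$.

In particular the $\alpha_i$ are distinct, so $E_i^*K_i^{-1}=t_iF_i$ for a scalar $t_i\neq0$. Since $E_i\neq0$, there is a highest weight vector for $U_{q_i}(\mathfrak{sl}_2)$ of positive weight. Applying $E_iE_i^*K_i^{-1}=t_iE_iF_i$ to it shows $t_i>0$. Replacing $E_i,F_i$ by $t_i^{-1/2}E_i,\ t_i^{1/2}F_i$ gives $E_i^*=F_iK_i$. The Serre relations for the $F_i$ follow by taking adjoints.

The degrees of $\Phi Z$ form a finite set which spans $\Gamma$ and is permuted by all $s_i$. So the $s_i$ generate a finite group, and it preserves some Euclidean inner product $(-,-)$ on $\Gamma$. Then $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$. Thus distinct $\alpha_i$ have nonpositive inner products. They also lie in the open half-space $\hgt>0$. Such vectors are linearly independent. Their Gram matrix is therefore positive definite, so $(a_{ij})$ is of finite type.
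\end{proof}

Let $G$ be the simply connected compact group with this Cartan matrix. We have $\delta(\alpha_i,\alpha_j)=a_{ij}\log q_i$, and this is symmetric in $i$ and $j$. So on the span $\Gamma'$ of the $\alpha_i$, the form $\delta$ is the one of Section \ref{sec_QG} for unique parameters $q^{(k)}\neq1$. In particular it is nondegenerate there. By Lemma \ref{lm_transparent} a), the left and right orthogonal complements of $\Gamma'$ agree. Calling this space $\z$, we get a decomposition
\begin{equation}\label{eq_decomposition}
\Gamma=\z\oplus\Gamma'
\end{equation}
for which $\delta$ is block diagonal. The $\Gamma'$-component of every degree of $\Phi X$ is an integral weight.

\begin{lemma}\label{lm_Rmatrix}
$\Theta$ is the image of the quasi-$R$-matrix $\Theta^q$.
\end{lemma}
\begin{proof}
Both have constant term $1$. Both satisfy \eqref{eq_intertwine} for all $E_i$, in the case of $\Theta^q$ by \eqref{eq_quasiR}. By Lemma \ref{lm_Nichols}, all degrees that occur in either are sums of simple roots. Suppose $\Theta_\gamma\neq\Theta^q_\gamma$ with $\gamma$ of minimal height. The component of \eqref{eq_intertwine} of degree $\gamma$ in the second leg shows that $\Theta_\gamma-\Theta_\gamma^q$ commutes with all $E_i\otimes1$. So some $\fE_X$ contains an element $y\neq0$ of degree $-\gamma$ that commutes with all $E_i$.

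Since $(\gamma,\gamma)>0$, there is an $i$ with $\alpha_i^\vee(\gamma)>0$. For the adjoint action of $U_{q_i}(\mathfrak{sl}_2)$ defined by the opposite coproduct, $E_i$ acts on $\fE_X$ by $a\mapsto[E_i,a]K_i^{-1}$. So $y$ is a highest weight vector of negative weight in a finite-dimensional module, which is impossible.
\end{proof}

\begin{remark}
In the language of \cite{CLR23}, Lemmas \ref{lm_Nichols} and \ref{lm_Cartan} identify $\Nichols^+$ with the Nichols algebra of the braiding matrix $e^{\delta(\alpha_i,\alpha_j)}$. Relation \eqref{eq_linking} is the Yetter--Drinfeld condition on generators, and Lemma \ref{lm_Rmatrix} says that the resulting functor to the relative Drinfeld center is braided.
\end{remark}

\section{Characterization of braided unitary tensor categories}

\subsection{Main theorem}

\begin{theorem}\label{thm_main}
Let $\UU$ be as in Assumption \ref{assumption}. Then there are $G$ and $q$ as in Section \ref{sec_QG}, a $\Xi$-graded unitary tensor category $\NN$ with an essentially unitary braiding, and a dominant braided unitary tensor functor
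$$\Psi:\UU\longrightarrow\NN\boxtimes_\Xi\Rep(G_q).$$
It has the following properties.
\begin{enumerate}[a)]
\item With $T$ running through the transparent simple objects of $\UU$,
$$\Hom(\Psi X,\Psi Y)\cong\bigoplus_T\Hom(X,T\otimes Y)\otimes\Hom(\Psi T,\one).$$
\item If $\UU$ has trivial M\"uger center, then $\Psi$ is an equivalence. In this case the categories $\Rep(G^{(k)}_q)_0$ of the simple factors $G^{(k)}$ are determined by $\UU$: they are the minimal tensor subcategories whose braiding is not essentially unitary.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\KK'=\KK\boxtimes\Hilb_\z^\delta$. Its braiding is essentially unitary. By \eqref{eq_decomposition}, an object of $\KK'\boxtimes\Rep(G_q)$ is the same as a $\Gamma$-graded object of $\KK$, with integral $\Gamma'$-degrees, together with endomorphisms $E_i,F_i$ as in Section \ref{sec_QG}. In this description the braiding is $u\chi\Theta^q$. By Lemma \ref{lm_Cartan}, $\Phi$ lifts to a $*$-functor
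$$\Psi:\UU\to\KK'\boxtimes\Rep(G_q).$$
It is a unitary tensor functor because the $E_i$ and $F_i$ are primitive. It is braided by \eqref{eq_factorization} and Lemma \ref{lm_Rmatrix}.

Let $\DD$ be the tensor subcategory of subobjects of the objects $\Psi X$. All $E_i$ are nonzero. So for each $k$ there is a simple object $N\boxtimes V$ of $\DD$ such that the $k$-th factor $V^{(k)}$ of $V$ is nontrivial. Its product with its conjugate contains $\one\boxtimes(V^{(k)}\otimes\bar V^{(k)})$, which generates $\Rep(G^{(k)}_q)_0$. Hence $\DD$ contains $\one\boxtimes\Rep(G_q)_0$.

If $V,V'$ are simple and have the same class in $\Xi$, then $V'\subset V\otimes(\bar V\otimes V')$ and $\bar V\otimes V'$ has class $0$. So whether $N\boxtimes V$ lies in $\DD$ depends only on $N$ and on the class $\xi$ of $V$. Let $\NN\subset\KK'\boxtimes\Hilb_\Xi$ be the tensor subcategory given by the pairs $(N,\xi)$ that occur, with the trivial braiding on $\Hilb_\Xi$. Then $\DD\cong\NN\boxtimes_\Xi\Rep(G_q)$, and $\Psi:\UU\to\DD$ is dominant.

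a) Decomposing $X\otimes\bar Y$ into simple objects gives the formula with $T$ running through all simple objects. By Lemma \ref{lm_invariants} only transparent $T$ contribute.

b) By a), the faithful functor $\Psi$ is full. Being dominant, it is an equivalence. A tensor subcategory whose braiding is not essentially unitary contains some $N\boxtimes V$ with $V$ nontrivial. As above, it then contains some $\Rep(G_q^{(k)})_0$. The latter categories have no nontrivial proper tensor subcategories, and their braidings are not essentially unitary, by Section \ref{sec_QG}.
\end{proof}

Conversely, every category \eqref{eq_product} is a braided unitary tensor category. Example \ref{exm_O2} shows that the hypothesis in b) cannot be dropped.

\subsection{Categories without tensor subcategories}

\begin{corollary}\label{cor_simple}
Let $\UU$ be a braided unitary tensor category which is not symmetric and has no tensor subcategories except $\Hilb$ and $\UU$. Then either the braiding is unitary, or $\UU\cong\Rep(G_q)_0$ as braided unitary tensor categories, with $G$ simple and $q\in\R_{>0}\setminus\{1\}$.
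\end{corollary}
\begin{proof}
For any nontrivial simple $X$, the object $X\oplus\bar X$ is a generator. The M\"uger center is a proper tensor subcategory, hence trivial. So Theorem \ref{thm_main} b) applies. If $G$ is nontrivial, then $\UU$ contains some $\Rep(G_q^{(k)})_0$ and is equal to it.

Otherwise the braiding is essentially unitary. The degrees of a nonzero real grading would form a nonzero free abelian group $A$ of finite rank, and the objects with degree in $2A$ would form a nontrivial proper tensor subcategory. So $\fa(\UU)=0$, and the braiding is unitary by Lemma \ref{lm_bounded}.
\end{proof}

\subsection{Application to self-adjoint braidings}

By Woronowicz's duality theorem \cite{Wo88}, \cite[Section 2.3]{NT13}, a unitary tensor category with a unitary tensor functor to $\Hilb$ is the representation category of a compact quantum group $\mathbb G$. Dominant unitary tensor functors over $\Hilb$ correspond to closed quantum subgroups. Such a subgroup is \emph{normal} if every irreducible representation of $\mathbb G$ with a nonzero invariant vector for the subgroup is trivial on the subgroup. These representations are then the irreducible representations of the quotient, see \cite[Section 2]{Wa09}.

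\begin{theorem}\label{thm_DR}
Let $\UU$ be a finitely generated unitary tensor category with a braiding such that $c_{X,Y}^*=c_{Y,X}$. Then $\UU\cong\Rep(\mathbb G)$ for a compact quantum group $\mathbb G$ with the following properties.
\begin{enumerate}[a)]
\item $\mathbb G$ has a normal closed quantum subgroup $L_\delta$, which is a Drinfeld--Jimbo deformation of a compact connected Lie group.
\item There is a $\Z_2$-grading $|\cdot|$ of $\UU$ such that $c_{X,Y}=(-1)^{|X||Y|}\,\mathrm{flip}\circ\chi\Theta^q$ for simple $X,Y$, where $\chi\Theta^q$ is the $R$-matrix of $L_\delta$.
\item The quotient $H=\mathbb G/L_\delta$ is an ordinary compact group, and $\Rep(H)$ is the M\"uger center of $\UU$.
\end{enumerate}
\end{theorem}
\begin{proof}
Self-adjointness means $w=1$. By Lemma \ref{lm_adjoint} we get $m=1$ and $b=1$. So $u$ is a symmetry on $\CC$, and $\delta$ is symmetric. Every simple object of $\CC$ is then a boson or a fermion. Hence $\KK$ has no simple objects other than $\one$ and possibly $\psi$, and it is a tensor subcategory of the category $\sHilb$ of super Hilbert spaces.

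The kernel of $\delta$ lies in $\z$. We replace $\Gamma$ by its quotient by this kernel, which changes neither the $K_i$ nor the braiding. Let $\Lambda$ be the subgroup generated by the degrees of $\Phi Z$. It contains all degrees, and hence the roots. It defines $L_\delta$, and $\Psi$ becomes a braided unitary tensor functor
$$\UU\longrightarrow\sHilb\boxtimes\Rep(L_\delta).$$
Forgetting the parity gives a unitary tensor functor $\UU\to\Rep(L_\delta)$. It is dominant, because the tensor subcategory generated by its image contains $\Rep(G_q)_0$ and has degrees generating $\Lambda$. So $\UU\cong\Rep(\mathbb G)$ with $L_\delta\subset\mathbb G$.

A simple object of $\sHilb\boxtimes\Rep(L_\delta)$ has positive twist if it is even and negative twist if it is odd. By Lemma \ref{lm_twist}, the image of a simple $X$ is therefore purely even or purely odd. This defines $|X|$ and proves b).

If a simple $X$ has a nonzero $L_\delta$-invariant vector, then $X$ is transparent by Lemma \ref{lm_invariants}. Conversely, let $X$ be transparent. Then $c_{X,Y}^*c_{X,Y}=c_{Y,X}c_{X,Y}=1$, so $\chi\Theta_{X,Y}$ is unitary for every $Y$. It is also triangular with positive diagonal part $\chi$, so $\chi=1$ on $\Phi X\otimes\Phi Y$. Thus all degrees of $\Phi X$ lie in the kernel of $\delta$ and are zero in the quotient. This means that $L_\delta$ acts trivially on $X$.

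Hence $L_\delta$ is normal, and the representations of the quotient form the M\"uger center. By b), the flip is an intertwiner between tensor products of such representations. So the Hopf algebra of the quotient is commutative, and the quotient is a compact group.
\end{proof}

\section{Appendix: Two facts on braided functors}

Let $\Psi:\UU\to\DD$ be a braided unitary tensor functor between arbitrary braided unitary tensor categories, and let $X\in\UU$ be simple.

\begin{lemma}\label{lm_twist}
The twist of every simple summand of $\Psi X$ is a positive multiple of $\theta_X$.
\end{lemma}
\begin{proof}
The functor $\Psi$ sends a standard solution of the conjugate equations for $X$ to some solution for $\Psi X$. The right partial trace defined by this solution is the standard partial trace of $(1\otimes a)f$, as a function of $f$, for a positive invertible $a\in\End(\Psi X)$. Since $(1\otimes a)c=c(a\otimes1)$, we get $\Psi(\theta_X)=\theta_{\Psi X}\,a$. The left side is a scalar, and $\theta_{\Psi X}$ acts on each simple summand by its twist. The claim follows.
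\end{proof}

\begin{lemma}\label{lm_invariants}
If $\Psi X$ has a nonzero transparent subobject, then $X$ is transparent.
\end{lemma}
\begin{proof}
Let $v:T\to\Psi X$ be nonzero with $T$ transparent. For $Y\neq0$ put $f=c_{Y,X}c_{X,Y}-1$. By naturality $\Psi(f)(v\otimes1)=0$. Let $r:\one\to Y\otimes\bar Y$ be the standard coevaluation. The partial trace $(1\otimes r^*)(f^*f\otimes1)(1\otimes r)$ is a scalar $\lambda\in\End(X)$. Applying $\Psi$ and composing with $v$ gives $\lambda v=0$. So $\lambda=0$, and $f=0$ because the partial trace is faithful.
\end{proof}

\end{document}
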